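# The Γ-limit of the two-dimensional Néel wall energy for arbitrary winding numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the reduced micromagnetic energy of a soft thin film, for $\mathbb S^1$-valued magnetisations of two variables, in the regime dominated by Néel walls. Compactness and the optimality of a single straight wall are known in this regime. We determine the full Γ-limit on a torus, with no $BV$ assumption on the limiting states. It is a line energy with an explicit density, which depends on the winding of the magnetisation inside the wall and is not additive in the winding number. We also obtain the leading-order energy of composite walls in the one-dimensional model of Ignat and Moser.

## 1 Introduction

A soft ferromagnetic film divides into domains separated by Néel walls. When the exchange length is small, one would like to replace the micromagnetic energy of such a pattern by an energy per unit length of wall. This paper justifies that reduction for in-plane magnetisations and computes the energy per unit length. The physical background can be found in [7, 9].

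### 1.1 The model

Let $\mathbb T=\mathbb R^2/\mathbb Z^2$. We identify $\mathbb R^2$ with $\mathbb C$ and write $z^\perp=iz$. For a winding vector $d\in\mathbb Z^2$, let $X_d$ be the set of phases $\phi\in L^1_{\rm loc}(\mathbb R^2)$ with $\phi(x+z)=\phi(x)+2\pi d\cdot z$ for all $z\in\mathbb Z^2$. The magnetisation is $m=e^{i\phi}$. With $L=|\log\varepsilon|$, we set
$$E_\varepsilon(\phi)=\frac L\pi\left(\varepsilon\int_{\mathbb T}|\nabla\phi|^2+\int_{\mathbb T\times(0,\infty)}|\nabla U|^2\right)$$
if $\phi\in H^1_{\rm loc}$, and $E_\varepsilon(\phi)=\infty$ otherwise. The stray field potential $U$ satisfies $\int\nabla U\cdot\nabla\zeta=\int_{\mathbb T}\zeta\operatorname{div}m$ for all test functions $\zeta$. Thus the second integral is $\|\operatorname{div}m\|^2_{\dot H^{-1/2}(\mathbb T)}$.

### 1.2 Néel walls

Bounded energy forces $\operatorname{div}m=0$ in the limit $\varepsilon\to0$. The limit can jump across a line with normal $\nu$ if $h=m\cdot\nu$ is the same on both sides. A transition through the direction $\pm\nu$ is a Néel wall, and it costs $(1\mp h)^2$ per unit length.

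DeSimone, Knüpfer and Otto [5] proved that the straight $180^\circ$ wall is asymptotically optimal among two-dimensional competitors. Ignat and Otto [14] extended this to general angles and proved compactness of $m$; see [3] for $\mathbb S^2$-valued maps. Ignat and Knüpfer [11] found the energy of a vortex with a $360^\circ$ wall. In one dimension, a Γ-limit in terms of $m$ is given in [10].

### 1.3 Winding number and wall energy

A large jump of the phase contains several Néel walls. Let $\nu=e^{i\beta}$. We call $(a,b,\nu)$ *admissible* if $\cos(a-\beta)=\cos(b-\beta)$, and we denote this value by $h$. Let $I$ be the set of integers $k$ such that $\beta+k\pi$ lies strictly between $a$ and $b$. Put $\gamma_k=1-(-1)^kh$, and let $p$ be the number of $k\in I$ with $\gamma_k>1$. Define
$$\sigma(a,b,\nu)=\sum_{k\in I}\gamma_k^2-2(p-1)_+\big(|h|-c_p\big)_+^2,\qquad c_p=\frac1{1+\sqrt{2p}}.\tag{1}$$
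An index enters or leaves $I$ only when $\gamma_k=0$, and $p$ changes only when $h=0$. So $\sigma$ is continuous on the admissible triples. Moreover,
$$\sigma(a,b,\nu)\le C\min\{|a-b|^4,|a-b|\}.\tag{2}$$

The sum in (1) is the energy of walls held apart from one another [6, 13]. Ignat and Moser [12] showed that the nonlocal term can bind several walls together. In [13] they proved that walls stay apart as $\varepsilon\to0$ if $|h|$ is below a threshold, which is $c_p$ for $2p-1$ walls. They suggested, without proof, that the walls collapse beyond it. The last term in (1) is the energy gained by this collapse.

### 1.4 Objective of the paper

The two-dimensional results above concern compactness or particular geometries. To our knowledge, the Γ-limit has not been identified, even for limits of bounded variation. We determine it on its whole domain.

Write $\operatorname{avg}_B$ for the mean over $B$, and let $\omega(\phi;B)=\operatorname{avg}_{x,y\in B}|\phi(x)-\phi(y)|$. Let $\mathcal A_d$ consist of all $\phi\in X_d$ such that $m^\perp=\nabla\psi$ for some $\psi\colon\mathbb R^2\to\mathbb R$ and, for every $\eta>0$,
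$$\sup_{0<r<1}\frac1r\int_{\mathbb T}\left[\Big(1-\frac{\operatorname{osc}_{B_r(x)}\psi}{2r}\Big)^{3/2}+\big(\omega(\phi;B_r(x))-\eta\big)_+\right]dx<\infty.\tag{3}$$
This class contains every $\phi\in X_d\cap BV_{\rm loc}$ with $\operatorname{div}m=0$. Indeed, the integrand is then at most $C|D\phi|(B_r(x))/r$, by Poincaré's inequality and the planar embedding $W^{2,1}\subset L^\infty$.

The jump set $J_\phi$ consists of the points $x$ where $\phi(x+r\,\cdot)$ converges in $L^1_{\rm loc}$, as $r\to0$, to a function with values $\phi^+\ne\phi^-$ on the half-planes $\{\pm z\cdot\nu>0\}$. If $\operatorname{div}m=0$, then $(\phi^-,\phi^+,\nu)$ is admissible, and we put
$$W(\phi;F)=\int_{J_\phi\cap F}\sigma(\phi^-,\phi^+,\nu)\,d\mathcal H^1,\qquad W(\phi)=W(\phi;\mathbb T).$$

### 1.5 Main results

**Theorem 1 (Γ-convergence).** *Let $d\in\mathbb Z^2$ and $\varepsilon_n\to0$.*

1. *If $\phi_n\in X_d$ and $\sup_nE_{\varepsilon_n}(\phi_n)<\infty$, then after adding multiples of $2\pi$, a subsequence converges in $L^1_{\rm loc}$ to an element of $\mathcal A_d$.*
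2. *If $\phi_n\in X_d$ and $\phi_n\to\phi\in\mathcal A_d$ in $L^1_{\rm loc}$, then $\liminf_nE_{\varepsilon_n}(\phi_n)\ge W(\phi)$.*
3. *If $\phi\in\mathcal A_d$, then $J_\phi$ is countably rectifiable, $W(\phi)<\infty$, and there are $\phi_n\in X_d$ with $\phi_n\to\phi$ in $L^1_{\rm loc}$ and $E_{\varepsilon_n}(\phi_n)\to W(\phi)$.*

Thus $E_\varepsilon$ Γ-converges to $W$, extended by $\infty$ outside $\mathcal A_d$. The Γ-limit in terms of $m$ is the minimum of this functional over the liftings in $X_d$. In particular, no two-dimensional microstructure is cheaper than the best one-dimensional profile, whatever the winding number.

A *polygonal state* is a $\phi\in X_d$ with $\operatorname{div}m=0$ that is constant on each cell of a periodic, locally finite polygonal partition.

**Theorem 2 (Approximation).** *Every $\phi\in\mathcal A_d$ is the $L^1_{\rm loc}$-limit of polygonal states $\phi_k$ with $W(\phi_k)\to W(\phi)$.*

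The last result concerns the model of [12], with the exchange parameter restored. For $h=\cos\alpha\in[0,1]$, let $\mathcal E_{h,\varepsilon}(w)$ be the infimum of
$$\tfrac12\left(\varepsilon\|m'\|_{L^2}^2+\|m_1-h\|_{\dot H^{1/2}}^2+\|m_1-h\|_{L^2}^2\right)$$
over all $m\colon\mathbb R\to\mathbb S^1$ whose phase increases by $2\pi w$.

**Theorem 3 (Prescribed winding number).** *For $\ell\in\mathbb N$ and $j\in\{0,1,2\}$,*
$$\lim_{\varepsilon\to0}\frac{2L}\pi\,\mathcal E_{h,\varepsilon}\Big(\ell+(j-1)\frac\alpha\pi\Big)=\ell(1+h)^2+(\ell-1+j)(1-h)^2-2(\ell-1)(h-c_\ell)_+^2.$$

Our starting point is the idea of [5, 14]: test $\operatorname{div}m$ with a set bounded by a *streamline*, that is, an orbit of $m^\perp$. The lower bound adds a family of nested streamlines, combined with weights that work however the walls cluster. For the upper bound, we show that only the rectifiable part of the limiting energy measure affects the limit state. We then build exact solutions of the eikonal equation on thin boxes aligned with the characteristics.

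### 1.6 Relation to other models

Line energies for divergence-free unit fields also arise from the Aviles–Giga functional [1] and the Rivière–Serfaty model [17]. Upper bounds at $BV$ limits of the former are due to Conti and De Lellis [2] and Poliakovsky [16]. In those models small jumps have a cubic cost, which matches the entropy production. Here the cost is quartic, and we do not use entropies.

For costs $|m^+-m^-|^q$ with $q>3$, lower semicontinuity fails [1]. This is compatible with Theorem 1, because $W$ also charges the jumps of the phase that a vortex requires. We do not treat boundary charges or $\mathbb S^2$-valued maps.

## 2 Preliminaries

Periodic objects are regarded as defined on $\mathbb R^2$ or on $\mathbb T$, as convenient. For a set of finite perimeter, $\partial A$ is the reduced boundary and $\nu$ the outer normal. Covering and density theorems for measures are used as in [8].

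### 2.1 One-dimensional profiles

**Lemma 4.** *Let $(a,b,e^{i\beta})$ be admissible and $\eta>0$. For small $\varepsilon$ there is $\varphi\colon\mathbb R\to\mathbb R$, equal to $a$ for $t\le-L^{-6}$ and to $b$ for $t\ge L^{-6}$, such that*
$$|\varphi'|\le\frac C{\varepsilon L^2},\qquad\int|\varphi'|\le C,\qquad\frac L\pi\|\cos(\varphi-\beta)-h\|^2_{\dot H^{1/2}(\mathbb R)}\le\sigma+\eta,$$
*where $C$ is independent of $\varepsilon$.*

*Proof.* Choose $f$ increasing from $0$ to $1$ on $[0,1]$ and constant on either side, with $\sqrt f$ and $\sqrt{1-f}$ Lipschitz and $\int f'^2$ close to $1$. Put $\chi_{\rho,R}(t)=f\big(\log(R/|t|)/\log(R/\rho)\big)$. Its radial extension to the half-plane has Dirichlet energy $\pi\int f'^2/\log(R/\rho)$.

We build $w=\cos(\varphi-\beta)-h$ from translates of such bumps. Their extensions will have gradients with disjoint supports, so the energies add. Let $\rho_0=\varepsilon L^2$, and let $R_0$ be a small multiple of $L^{-6}$.

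If $p=0$ or $|h|\le c_p$, place the bumps $((-1)^k-h)\chi_{\rho_0,R_0}$, $k\in I$, side by side in order. This gives $\sum\gamma_k^2$.

Otherwise, use such bumps only for indices before the first, or after the last, $k$ with $\gamma_k>1$. For the remaining $2p-1$ indices, let $c=c_p\operatorname{sign}h$, and use one bump $(c-h)\chi_{R_1,R_0}$ with $\log(R_0/R_1)=sL$. On its plateau, add the bumps $((-1)^k-c)\chi_{\rho_0,R_1/(4p)}$ side by side. By (19) in the appendix, these contribute $(|h|-c_p)^2/s+2p/(1-s)$. The minimum over $s\in(0,1)$ is $(|h|-c_p+\sqrt{2p})^2$, and by (20) the total is $\sigma$.

In both cases, $h+w$ takes the values $(-1)^k$ in order. Define $\varphi$ by the appropriate branch of $\arccos(h+w)$ between these places. The Lipschitz bound follows from the choice of $f$. The variation is bounded because $w$ has a bounded number of monotone pieces. ∎

### 2.2 The flux through a streamline

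From here to the end of Section 3, $\phi_n\in X_d$ is a sequence with $\sup E_{\varepsilon_n}(\phi_n)<\infty$. By density we may assume that $\phi_n$ is smooth. After passing to a subsequence,
$$\frac{L_n}\pi\Big(\varepsilon_n|\nabla\phi_n|^2+\int_0^\infty|\nabla U_n|^2dx_3\Big)dx\rightharpoonup\mu,\qquad m_n\overset*\rightharpoonup m.$$
Then $\operatorname{div}m=0$, so $m^\perp=\nabla\psi$ with $\psi$ 1-Lipschitz. The next lemma is a version of the interpolation inequality of [5, 14].

**Lemma 5.** *Let $K$ be compact, with diameter less than $1/2$. Let $u_n$ be uniformly bounded functions supported in $K$, and $\Lambda_n$ bounded numbers, such that*
$$\operatorname{avg}_{|z|=r}\|u_n(\cdot+z)-u_n\|_{L^2}^2\le\frac2\pi\Lambda_nr+Cr^2\qquad(0<r\le1/2).$$
*Then $\left|\int u_n\operatorname{div}m_n\right|\le\sqrt{\mu(K)\Lambda_n}+o(1)$.*

*Proof.* We omit the index $n$. The hypothesis with $r=\varepsilon$ gives $\sum_k\min\{1,\varepsilon^2|k|^2\}|\hat u(k)|^2\le C\varepsilon$. Let $v$ be the harmonic extension of $u$ to $\mathbb T\times(0,\infty)$, and $w=v(\cdot,\varepsilon)$. Then $\|u-w\|_2^2\le C\varepsilon$ and $\|\nabla w\|_2^2\le C/\varepsilon$. Hence
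$$\Big|\int(u-w)\operatorname{div}m\Big|\le C\sqrt\varepsilon\,\|\nabla\phi\|_2\le CL^{-1/2}.$$
Using the gradient bound for $|z|<\varepsilon$ and the hypothesis for $\varepsilon\le|z|\le1/2$, we find
$$\|w\|^2_{\dot H^{1/2}}=\frac1{4\pi}\int_{\mathbb R^2}\frac{\|w(\cdot+z)-w\|_2^2}{|z|^3}dz\le\frac L\pi\Lambda+C.$$
Now $\int w\operatorname{div}m=\int\nabla U\cdot\nabla v(\cdot,\cdot+\varepsilon)$. Let $V$ be a neighbourhood of $K$. Over $\mathbb T\setminus V$, the Dirichlet energy of $v$ is bounded, while $\|\nabla U\|_2\to0$. Apply the Cauchy–Schwarz inequality over $V$, and let $V$ shrink to $K$. ∎

The hypothesis holds for $u_n=\zeta1_{A_n}$, with $\Lambda_n=\int_{\partial A_n}\zeta^2d\mathcal H^1$, if $\zeta$ is Lipschitz and the perimeters are bounded.

**Corollary 6.** *Let $A_n\subset K$ have finite perimeter. Suppose that $m_n=\nu$ on $\partial A_n$, except on a part of length at most $b$. (The same applies with $-\nu$.) Then the perimeters are bounded, and*
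$$\limsup_n\Big|\int_{A_n}\operatorname{div}m_n\Big|\le\sqrt{2b\mu(K)}+\mu(K).\tag{4}$$
*Along a subsequence, $\mathcal H^1|_{\partial A_n}\rightharpoonup\lambda$ and $1_{A_n}\operatorname{div}m_n\to g\lambda$ as distributions, where $g^2\lambda\le\mu$.*

*Proof.* We have $|\int_{A_n}\operatorname{div}m_n|\ge\operatorname{Per}A_n-2b$. Lemma 5 for $1_{A_n}/\sqrt{1+\operatorname{Per}A_n}$ therefore bounds the perimeters, and Lemma 5 for $1_{A_n}$ gives (4).

The limiting distribution, applied to $\zeta$, has square at most $\mu(\operatorname{supp}\zeta)\int\zeta^2d\lambda$. So it is of the form $g\lambda$, and $(\int_Fg\,d\lambda)^2\le\mu(F)\lambda(F)$ for compact $F$. Differentiating with respect to $\lambda$ gives $g^2\lambda\le\mu$. ∎

For a measure $\rho$ and a countably rectifiable set $\Sigma$, let $\rho^\Sigma$ be the absolutely continuous part of $\rho$ with respect to $\mathcal H^1|_\Sigma$. Choose $S$ to maximise $\mu^S(\mathbb T)$; the union of a maximising sequence will do. We write
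$$\mu_*=\mu^S=\Theta\,\mathcal H^1|_S,\qquad G=\Theta+\sqrt\Theta,$$
with $\Theta>0$ on $S$ and $\Theta=0$ elsewhere. In Corollary 6 we then have $g^2\lambda^\Sigma\le\mu_*$ for every $\Sigma$.

### 2.3 Nested streamlines

The following lemma rests on the classical description of nonsingular flows on an annulus, going back to Kneser [15]. Closed orbits were used to detect $360^\circ$ walls in [11].

**Lemma 7.** *Let $\phi$ be smooth, $R=[a,b]\times[-s,s]$, $I$ a finite set of consecutive integers, and $0<\eta<1$. There are sets $E_k\subset R$ of finite perimeter, increasing in $k\in I$, with these properties.*

1. *The sets $\partial E_k\cap\mathring R$ are disjoint, and $m=(-1)^k\nu$ on $\partial E_k\cap\mathring R$.*
2. *The trace of $1_{E_k}$ is $1$ at points of the left side where $\phi\le k\pi-\eta$, and $0$ at points of the right side where $\phi\ge k\pi+\eta$.*

*Proof.* Extend $\phi|_R$ smoothly to a cylinder $\mathbb R\times(\mathbb R/T\mathbb Z)$. In a layer of width $\delta$ to the left of $x_1=a$, interpolate down to a very negative constant, and keep that value further left. To the right of $x_1=b$, interpolate up to a very large constant in the same way. We take both constants outside $\pi\mathbb Z$.

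*Step 1: an index.* Let $\Gamma$ be an essential simple closed $C^1$ curve, lifted to the plane and oriented upwards. The chords $\Gamma(t')-\Gamma(t)$, $t<t'$, have a continuous argument $\vartheta(t,t')$, normalised to tend to $\pi/2$ as $t'-t\to\infty$. It extends to $t=t'$ by the tangent. Then $\beta(t)=\vartheta(t,t)-\pi/2$ is periodic, and $e^{i\beta}$ is the normal pointing to the right.

Suppose that $|\alpha|<\pi/2$ and that one of the open rays from $\Gamma(t)$ in the directions $\pm e^{i\alpha}$ misses $\Gamma$. Then one of $\vartheta(t,\cdot)$ and $\vartheta(\cdot,t)$ stays in $(\alpha,\alpha+2\pi)$, and the other stays in $(\alpha-\pi,\alpha+\pi)$. Therefore
$$|\beta(t)-\alpha|\le\pi/2.\tag{5}$$

Closed streamlines are essential, since $m$ has no zeros. On each of them $\phi-\beta=k\pi$ for an integer $k$, which we call its index. A closed transversal has $k\pi<\phi-\beta<(k+1)\pi$ for some $k$, and we give it the index $k+\frac12$.

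*Step 2: every index in $I$ occurs.* By the Poincaré–Bendixson theorem, the closed streamlines form a compact family, ordered from left to right. The index is locally constant on it.

In each complementary annulus, every orbit runs from one end to the other. Hence any two essential closed transversals there are isotopic through transversals, along the flow, and have the same index. Such transversals exist $C^1$-close to each boundary orbit. So the index changes by at most $1$ across the annulus.

Vertical circles far to the left have index below $\min I$, and those far to the right have index above $\max I$. Thus the leftmost closed streamline $\Gamma_k$ of index at least $k$ has index exactly $k$. Let $E_k$ be the part of $R$ to the left of $\Gamma_k$. Statement 1 follows.

*Step 3: traces.* Let $x$ lie on the left side, with $\phi(x)\le k\pi-\eta$. Consider the ray that arrives at $x$ from the left with direction $\alpha=\pi/2-\eta/4$. If $\delta$ is small, then $\phi\le k\pi-\eta/2$ on the whole ray. At its first intersection with $\Gamma_k$, inequality (5) would give $\phi=k\pi+\beta\ge k\pi-\eta/4$. So there is no intersection. The right side is treated with $\alpha=-\pi/2+\eta/4$. ∎

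## 3 Limits of sequences with bounded energy

### 3.1 Characteristics

**Proposition 8.** *Let $V$ be open and convex, with diameter less than $1/2$. For $x\in V$ and $0<a<1$, there are $z_\pm\in\partial V$ such that*
$$(1-a)\big(|z_+-x|+|x-z_-|\big)-\big(\psi(z_+)-\psi(z_-)\big)\le\int_{V\cap\{G>a\}}G\,d\mathcal H^1.\tag{6}$$
*Consequently, for $r<1/4$,*
$$2r-\operatorname{osc}_{B_r(x)}\psi\le C\sqrt{r\,\mu_*(B_r(x))}.\tag{7}$$
*Moreover, $|m|=1$ almost everywhere and $m_n\to m$ in $L^1$.*

*Proof.* The streamline $\gamma_n$ through $x$ leaves $V$ in both directions, by the Poincaré–Bendixson theorem. It cuts off a set $A_n\subset V$ with outer normal $m_n$. By Corollary 6, we may assume that $A_n\to A$ and that the unit speed curves $\gamma_n$ converge uniformly to a 1-Lipschitz curve $\gamma$.

For $\zeta\in C_0^\infty(V)$,
$$\int_{A_n}\zeta\operatorname{div}m_n=\int\zeta(\gamma_n)\big(1-(\psi\circ\gamma_n)'\big)dt-\int_{A_n}(m_n-m)\cdot\nabla\zeta.$$
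The last term tends to $0$. So, in $V$,
$$\lambda=\gamma_\#dt,\qquad g\lambda=\gamma_\#\big((1-(\psi\circ\gamma)')\,dt\big),\qquad g\lambda-\lambda=\operatorname{div}(1_Am).$$
As $m$ is divergence-free and $|m|\le1$, the last measure is bounded by $\mathcal H^1|_{\partial A}$.

Follow $\gamma$ from $x$ in both directions up to the first points $z_\pm\in\partial V$. Let $\Sigma$ be the image of this arc and $l$ its length. Write $\lambda^\Sigma=N\mathcal H^1|_\Sigma$. Then $g^2N\le\Theta$ and $N\le1+gN$. Hence $(gN)^2\le\Theta(1+gN)$, which gives $gN\le G$.

By the area formula, the times with $\gamma'\neq0$ contribute only to the absolutely continuous part of $g\lambda$. Therefore
$$l-\big(\psi(z_+)-\psi(z_-)\big)\le\int_\Sigma G\,d\mathcal H^1\le al+\int_{V\cap\{G>a\}}G\,d\mathcal H^1.$$
This proves (6). Since $G\le3\Theta/a$ where $G>a$, optimising over $a$ gives (7).

At almost every point, $\psi$ is differentiable and $\mu_*(B_r)=o(r)$. There (7) gives $|\nabla\psi|=1$. Strong convergence follows. ∎

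### 3.2 Compactness of the phase

**Proposition 9.** *After adding multiples of $2\pi$, a subsequence of $\phi_n$ converges in $L^1_{\rm loc}$ to some $\phi\in X_d$. For all $r<1/12$ and $\xi\in\mathbb S^1$, and concentric balls,*
$$\omega(\phi;B_r)\le C\left(\operatorname{avg}_{B_{3r}}|m-\xi|+\sqrt{\frac{\mu_*(B_{3r})}r}+\frac{\mu_*(B_{3r})}r\right).\tag{8}$$

*Proof.* Choose coordinates at the centre such that $\xi=e^{i\pi/4}$. Consider rectangles $R=[a,b]\times[-s,s]$ with $-r<a<b<r<s<2r$.

*Step 1: an estimate with $\mu$.* Apply Lemma 7 to $\phi_n$, with $\eta=1/2$ and with $I$ running from an odd to an even number. Let $A_n=\bigcup_{k\text{ even}}E_k^n\setminus E_{k-1}^n$. Its outer normal in $\mathring R$ is $m_n$, so
$$1_{A_n}\operatorname{div}m_n=\rho_n+\rho_n'+\operatorname{div}\big(1_{A_n}(m_n-\xi)\big),\tag{9}$$
where $\rho_n=(1-\xi\cdot m_n)\mathcal H^1|_{\partial A_n\cap\mathring R}$ and $|\rho_n'|\le|m_n-\xi|\,\mathcal H^1|_{\partial R}$.

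Let $T_k^n=\nu_1\mathcal H^1|_{\partial E_k^n\cap\mathring R}$. Its projection to the vertical axis has density $1$ on
$$Y_k^n=\big\{y:\ \phi_n(a,y)<k\pi-\tfrac12,\ \ \phi_n(b,y)>k\pi+\tfrac12\big\}.$$
If $k$ is odd and $\nu_1>0$, then $m_n\cdot e_1<0$, so $1-\xi\cdot m_n\ge1/4$. Thus
$$4\rho_n\ge\sum_{k\text{ odd}}(T_k^n)_+,\qquad4\rho_n(R)\ge\sum_{k\text{ odd}}|Y_k^n|.$$
Since $\xi$ is bounded away from the direction $e^{i\pi}$, for large enough $I$ we also have
$$\int_{-s}^s\big(\phi_n(b,y)-\phi_n(a,y)\big)_+dy\le2\pi\sum_{k\text{ odd}}|Y_k^n|+C\int_{\partial R}|m_n-\xi|.\tag{10}$$

Take total masses in (9) and use (4). The left-hand side of (10) is then at most
$$C\int_{\partial R}|m_n-\xi|+C\sqrt{r\mu(B_{3r})}+C\mu(B_{3r})+o(1).$$
This is uniform in $R$, because (4) applies to any sequence of rectangles. The same holds in the frames rotated by multiples of $\pi/2$, with odd and even interchanged where $\xi_1<0$.

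Averaging over $a,b,s$ bounds $\limsup_n\omega(\phi_n;B_r)$ by the right-hand side of (8), with $\mu$ in place of $\mu_*$. Cover $\mathbb T$ by $O(r^{-2})$ such balls, choosing $\xi$ optimally in each. It follows that $\phi_n$ is bounded in $L^1_{\rm loc}$ up to constants. It also follows that $\phi_n$ is asymptotically within $o_r(1)$ of a finite-dimensional space. This proves compactness.

*Step 2: replacing $\mu$ by $\mu_*$.* For almost every $R$, a subsequence of $\phi_n$ converges to $\phi$ in $L^1(\partial R)$. Fix such an $R$ and fix $I$. Pass to limits $E_k$, $A$, $T_k$, $\rho$, $\rho'$, and let $\Sigma=\partial R\cup\bigcup_k\partial E_k$.

The measure $T_k^n$ differs from $-\partial_11_{E_k^n}$ by a measure bounded by $\mathcal H^1|_{\partial R}$. Hence $T_k\ll\mathcal H^1|_\Sigma$. Its projection has density $1$ on the set $Y_k$ defined with $\phi$ in place of $\phi_n$. So $4\rho^\Sigma(R)\ge\sum_{k\text{ odd}}|Y_k|$.

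In the limit of (9), the last term has total mass zero and is bounded by $2\mathcal H^1|_{\partial A}$. Taking absolutely continuous parts gives
$$\rho^\Sigma(R)\le\int g\,d\lambda^\Sigma+\int_{\partial R}|m-\xi|.$$
The same argument with $0$ in place of $\xi$ gives $\lambda^\Sigma(R)\le\int g\,d\lambda^\Sigma+Cr$. Since $(\int g\,d\lambda^\Sigma)^2\le\mu_*(R)\lambda^\Sigma(R)$, we obtain
$$\int g\,d\lambda^\Sigma\le C\sqrt{r\mu_*(R)}+\mu_*(R).$$
Now let $I$ exhaust $\mathbb Z$, use (10) for $\phi$, and average as before. ∎

### 3.3 Traces

**Proposition 10.** *At $\mathcal H^1$-almost every $x\in S$, the functions $\phi(x+r\,\cdot)$ converge in $L^1_{\rm loc}$ to a function that is constant on each side of the tangent line. Moreover, $\mathcal H^1(J_\phi\setminus S)=0$.*

*Proof.* Take $x\in S$ where $\mu_*$ has a tangent line, say $\{z_1=0\}$, and where $\psi$ is differentiable along it. Any limit $\psi_*$ of $(\psi(x+r\,\cdot)-\psi(x))/r$ equals $hz_2$ on that line, with $h$ independent of the limit.

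By (7), every point off the line is the midpoint of a segment on which $\psi_*$ has slope $1$. Two consecutive such segments are collinear, as $\psi_*$ is 1-Lipschitz. So each segment extends until it meets the line.

If it is parallel to the line, then it extends indefinitely, which forces $\psi_*$ to be affine. Otherwise, comparison with the values $hz_2$ shows that its direction has second component $h$. In either case, $\psi_*=hz_2\pm\sqrt{1-h^2}\,z_1$ at each point. By continuity the sign is constant on each half-plane. The gradients converge strongly because they have unit length.

Now (8) shows that $\phi(x+r\,\cdot)$ is asymptotically constant on compact subsets of each half-plane. On balls centred on the line, (8) bounds the mean oscillation uniformly. Hence a strip of width $\delta$ contributes only $O(\delta)$ to the $L^1$-error.

So the $L^1(B_1)$-distance from $\phi(x+r\,\cdot)$ to the set of two-valued functions with $\cos\phi^\pm=h$ tends to $0$. That set is uniformly discrete, and $\phi(x+r\,\cdot)$ depends continuously on $r$. Thus there is a single limit.

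At $\mathcal H^1$-almost every $x\notin S$, we have $\mu_*(B_r(x))=o(r)$. Then every $\psi_*$ is affine, and (8) gives $\omega(\phi;B_r(x))\to0$. So $x\notin J_\phi$. ∎

### 3.4 Flatness estimates

For $0<\tau<1$, define
$$\theta_\tau(x)=\Big(\tau+8-\tau^{-1}\operatorname{osc}_{B_{4\tau}(x)}\psi\Big)^{1/2}\in[\sqrt\tau,3].$$
Lemma 15 in the appendix provides a direction $e_\tau(x)$. It shows that $\psi$ is nearly affine on a box of length $\tau$ and width $\theta_\tau(x)\tau$ with this axis.

**Proposition 11.** *The limit $\phi$ belongs to $\mathcal A_d$, and*
$$\lim_{\vartheta\to0}\limsup_{\tau\to0}\frac1\tau\int_{\mathbb T}\min\{\theta_\tau,\vartheta\}^3=0.\tag{11}$$

*Proof.* Fix $M\ge1$ and a small $\tau$. For dyadic $\theta$ with $\theta^2\ge2\tau$, let
$$Z_\theta=\{\theta\le\theta_\tau<2\theta,\ \ \theta_{4\tau}\le M\theta_\tau\}.$$
For $x\in Z_\theta$, let $V(x)$ be the part of $B_{4\tau}(x)$ within distance $N\theta\tau$ of the axis $x+\mathbb Re_{4\tau}(x)$. Apply (6) with $a=\theta^2/64$, and put
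$$\delta=|z_+-x|+|x-z_-|-\psi(z_+)+\psi(z_-).$$
If both $z_\pm$ lie on the circle, then $\delta\ge\theta^2\tau/2$ by the definition of $\theta_\tau$. Otherwise the same bound follows from Lemma 15(ii) at scale $4\tau$, provided that $N=N(M)$ is large. Thus
$$\int_{V(x)\cap\{G>\theta^2/64\}}G\,d\mathcal H^1\ge\theta^2\tau/4.$$

If $V(x)$ and $V(x')$ meet, their directions differ by at most $C_M\theta$, by Lemma 15(iii). So $x'$ lies in a box of area $C_M\theta\tau^2$ about $x$. A maximal disjoint family therefore gives
$$|Z_\theta|\le\frac{C_M\tau}\theta\int_{\{G>\theta^2/64\}}G\,d\mathcal H^1.$$
Summing over $\theta$, we obtain
$$\int_{\mathbb T}\min\{\theta_\tau,\vartheta\}^3\le M^{-3}\int_{\mathbb T}\theta_{4\tau}^3+C\tau^{3/2}+C_M\tau\int G\min\{G,\vartheta^2\}\,d\mathcal H^1.$$
For $\vartheta\le3$, the last integrand is at most $C\Theta$. Iterating with $M=2$ and $\vartheta=3$ gives $\int\theta_\tau^3\le C\tau$, which is the first half of (3). Letting $\tau\to0$, then $\vartheta\to0$, then $M\to\infty$ gives (11).

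For the second half of (3), take $\vartheta$ small in terms of $\eta$, and let $\tau=r/\vartheta$. Where $\theta_\tau(x)\le\vartheta$, Lemma 15(iv) and (8) give $\omega(\phi;B_r(x))\le\eta+C_\eta\mu_*(B_{3r}(x))/r$. The remaining points form a set of measure at most $C_\eta r$, on which $\omega\le C+C\mu_*(B_{3r}(x))/r$. Integration in $x$ concludes the proof. ∎

## 4 Polygonal states

### 4.1 Recovery sequences

**Proposition 12.** *For a polygonal state $\phi$, there are $\phi_\varepsilon\to\phi$ in $L^1_{\rm loc}$ with $\limsup E_\varepsilon(\phi_\varepsilon)\le W(\phi)$.*

*Proof.* Insert the profile of Lemma 4 across each edge. Let $r=L^{-3}$. The modified strips are disjoint outside the balls $B_r(v)$ about the vertices. In $B_{2r}(v)\setminus B_r(v)$, interpolate the phase to a constant, which we keep in $B_r(v)$. Then
$$|\nabla\phi_\varepsilon|\le\frac C{\varepsilon L^2},\qquad\int_{B_\rho}|\nabla\phi_\varepsilon|\le C\rho\quad(\rho\le1).$$
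So $\varepsilon\int|\nabla\phi_\varepsilon|^2\le CL^{-2}$.

For an edge $e$, let $w_e$ be the function $\cos(\varphi-\beta)-h$ of the normal coordinate. Let $\zeta_e$ be a cut-off in the tangential coordinate, equal to $0$ within $3r$ of the ends and to $1$ beyond $4r$. Put $V=\sum_e\zeta_ew_e\nu_e$. Then $\operatorname{div}m_\varepsilon=\operatorname{div}V+f$, where $|f|\le C|\nabla\phi_\varepsilon|$ and $f$ is supported in the balls $B_{5r}(v)$.

The kernel of the $\dot H^{-1/2}$-norm is $O(1/|x-y|)$, and $\int|f(y)|\,|x-y|^{-1}dy\le CL$. Hence $\|f\|_{\dot H^{-1/2}}^2\le CrL=CL^{-2}$.

Next, $\|\operatorname{div}V\|_{\dot H^{-1/2}}\le\|V\|_{\dot H^{1/2}}$. The inequality $|k|\le|k_1|+|k_2|$ gives
$$\|\zeta_ew_e\|^2_{\dot H^{1/2}(\mathbb R^2)}\le\mathcal H^1(e)\|w_e\|^2_{\dot H^{1/2}(\mathbb R)}+CL^{-6}/r.$$
The supports for different edges, including periodic copies, are at distance at least $cr$. As the interaction kernel is $C|x-y|^{-3}$, the cross terms total $O(L^{-12}/r^3)$. All errors are thus $o(1/L)$. Finally, let $\eta\to0$ in Lemma 4. ∎

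### 4.2 Construction of polygonal states

**Proposition 13.** *Every $\phi\in\mathcal A_d$ is the $L^1_{\rm loc}$-limit of polygonal states $\tilde\phi_\tau$, as $\tau\to0$, with bounded $W(\tilde\phi_\tau)$.*

The proof combines the Lax–Oleinik formula with pyramid-type solutions of the eikonal equation, as in [4]. Its estimates are used again in Section 5.2.

*Proof.* We choose absolute constants: first a small $s$, then a large $M$, and a small $\eta_0$. The parameter $\theta_0>0$ is any number that is small enough in terms of these. Constants $C$ do not depend on $\theta_0$. Let
$$\psi_0=(1-\tau)\psi,\qquad\psi_1(x)=\tau+\min_{\overline B_\tau(x)}\psi_0.$$
Then $\psi_1$ is 1-Lipschitz, $\psi_0\le\psi_1\le\psi_0+\tau$, and
$$\psi_1(z)\le\psi_0(y)+\tau+(1-\tau)(|z-y|-\tau)_+\quad\text{for all }y,z.\tag{12}$$

Call $x$ *flat* if $\theta_\tau(x)\le\theta_0$, and then put $\kappa=M\theta_\tau(x)$. Otherwise call $x$ *singular*, and put $\kappa=1/2$. With $e=e_\tau(x)$ and $z-x=z_\parallel e+z_\perp e^\perp$, define the boxes
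$$T(x,a)=\{|z_\parallel|\le a\tau,\ |z_\perp|\le2a\kappa\tau\}.$$
We call $T(x,s/100)$ the *core*.

*Step 1: a local solution.* We construct a piecewise affine function $P$ on $T(x,2s)$, with $|\nabla P|=1$ and $P\ge\psi_1-C\tau$, such that
$$P\le\psi_1+\tfrac1{16}s\tau^2\ \text{ on the core},\qquad P\ge\psi_1+\tfrac14s\tau^2\ \text{ on }\partial T(x,s),\tag{13}$$
$$|\nabla P-e|\le C\kappa,\qquad|\Delta P|(T(x,s))\le C\kappa\tau.\tag{14}$$

Take a finite $s\tau^2/32$-net of points $x'$ in the core. For each of them choose a minimum point $y$ of $\psi_0$ in $\overline B_\tau(x')$. Let $C_y(z)=\psi_0(y)+|z-y|$. Then $\min_yC_y\le\psi_1+s\tau^2/16$ on the core. By (12),
$$C_y(z)\ge\psi_1(z)+\tfrac12s\tau^2\quad\text{if }|z-y|\ge\tau+\tfrac12s\tau.\tag{15}$$
Replace $|z-y|$ in $C_y$ by $\max_k(z-y)\cdot e^{2\pi ik/N}$, with $N$ very large, and let $f$ be the minimum of the resulting functions. We take $P=\max\{f,Z\}$, with a convex function $Z$ chosen as follows.

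If $x$ is flat, let
$$Z=\psi_1(x)+z_\parallel\cos\kappa+|z_\perp|\sin\kappa-\tfrac15s\kappa^2\tau.$$
By Lemma 15(i) and the choice of $s$ and $M$, we have $|\psi_1-\psi_1(x)-z_\parallel|\le s\kappa^2\tau/100$ on $T(x,s)$. Hence $Z\le\psi_1$ on the core. On the two long sides of $T(x,s)$ and on the end $z_\parallel=-s\tau$, we get $Z\ge\psi_1+s\kappa^2\tau/4$. Note that $\kappa^2\ge\tau$.

Lemma 15(i) also gives $\psi(x')-\psi(y)\ge\tau-C\kappa^2\tau$. So $y=x'-\tau e+O(\kappa\tau)$ by Lemma 15(ii). Therefore (15) applies on the end $z_\parallel=s\tau$, and $|\nabla f-e|\le C\kappa$ on $T(x,2s)$.

If $x$ is singular, let
$$Z=\psi_1(x)+\max\{|z_\parallel|,|z_\perp|\}-\tfrac15s\tau.$$
Again $Z\le\psi_1$ on the core. For $z\in\partial T(x,s)$ and each $y$, either (15) applies, or (12) gives $\psi_1(z)\le\psi_1(x')+s\tau/2\le Z(z)-s\tau/4$. This proves (13) in both cases.

It remains to estimate $\Delta P$. If some $y$ lies within $\tau/2$ of $x$, then $f\le Z$, so $P=Z$ and (14) is clear. Otherwise $\Delta C_y\le C/\tau$ on $T(x,2s)$ for all $y$.

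The Laplacians of the polygonal cones converge weakly to those of the round cones as $N\to\infty$. The sets on which different $C_y$ realise the minimum overlap only in null sets. So Lemma 16 gives, for large $N$,
$$(\Delta f)_+(T(x,2s))\le C|T(x,2s)|/\tau\le C\kappa\tau.$$
Use (21) with cut-offs adapted to the boxes, for which $\int|\nabla\zeta|\le C\tau$. We first get $|\Delta f|(T(x,3s/2))\le C\kappa\tau$. Since $(\Delta P)_-\le(\Delta f)_-$, a second application gives (14).

*Step 2: gluing.* Choose centres $x_1,x_2,\dots$ in $\mathbb T$ successively, each maximising $\theta_\tau$ outside the interiors of the previous cores. The process stops, since $\kappa\ge\sqrt\tau$. Then the cores cover $\mathbb T$, and the numbers $\kappa_j$ are nonincreasing. Extend the choices periodically, write $T_j=T(x_j,s)$, and define
$$\tilde\psi(z)=\min\{P_j(z):z\in T_j\}.$$
By (13), no $P_j$ attains this minimum near $\partial T_j$. So $\tilde\psi$ is continuous and piecewise affine, its gradient is periodic and of unit length, and $|\tilde\psi-\psi_0|\le C\tau$.

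Write $j\sim k$ if $T(x_j,2s)$ meets $T(x_k,2s)$. Then $|e_j-e_k|\le C\max\{\kappa_j,\kappa_k\}$ by Lemma 15(iii). This has two consequences.

- The boxes $T(x_j,c)$ are disjoint for a small absolute constant $c$. Otherwise a later centre would lie inside an earlier core.
- If $k\sim j$ and $\kappa_k\le\kappa_j$, then $T_k\subset T(x_j,C)$.

Comparing areas, we obtain
$$\sum_{k\sim j,\ \kappa_k\le\kappa_j}\kappa_k\le C\kappa_j,\qquad\sum_{x_k\in B_{3\tau}(z)}\kappa_k\le C\quad\text{for all }z.$$

*Step 3: the jumps of $\nabla\tilde\psi$.* Lemma 16 and (14) give $|\Delta\tilde\psi|(T_j)\le C\tau\sum_{k\sim j}\kappa_k$. In particular, $|\Delta\tilde\psi|(B_\tau(z))\le C\tau$ for every $z$.

A jump between pieces of $P_j$ and $P_k$, with $\kappa_k\le\kappa_j$, lies in $T_j$ and has size at most $C\kappa_j$. Let $\Omega$ be the set of points at distance more than $2\tau$ from all singular centres. With sums over flat centres only,
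$$\int_\Omega|[\nabla\tilde\psi]|^4d\mathcal H^1\le C\tau\sum_{j\sim k}\kappa_j^3\kappa_k\le C\tau\sum_j\kappa_j^4\le\frac C\tau\int_{\mathbb T}\min\{\theta_{4\tau},\theta_0\}^3.\tag{16}$$

To verify the last inequality, take $z\in T(x_j,c)$, and let $\theta'=\theta_{4\tau}(z)$ and $e'=e_{4\tau}(z)$. Lemma 15(iii) gives $|e'-e_j|\le C(\kappa_j+\theta')$. So $x_j$ is within $Cc(\kappa_j+\theta')\tau$ of the axis $z+\mathbb Re'$. Apply Lemma 15(i) at $z$ to the points $x_j\pm4\tau e'$. It gives
$$\theta_\tau(x_j)^2\le C\theta'^2+Cc^2\kappa_j^2.$$
For small $c$, this means $\kappa_j\le C\theta'$. Integration over the disjoint boxes $T(x_j,c)$ proves (16).

The singular centres are $c\tau$-separated. Since $\tau\theta_\tau^2$ is 2-Lipschitz, $\theta_\tau\ge\theta_0/2$ on a ball of radius $\theta_0^2\tau/4$ about each of them. By (3), there are at most $C(\theta_0,\phi)/\tau$ of them.

*Step 4: the phase.* Divide $\mathbb T$ into squares $Q$ of side $\rho\in[\theta_0\tau/2,\theta_0\tau]$, with centres $x_Q$. Let $\phi_Q=\operatorname{avg}_Q\phi$ and $\omega_Q=\omega(\phi;B_{3\rho}(x_Q))$. Call $Q$ *good* if $\omega_Q\le\eta_0$ and no singular centre lies within $3\tau$ of $x_Q$. Otherwise call it *bad*.

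On $Q$, let $\tilde\phi_\tau$ be the argument of $-i\nabla\tilde\psi$ in $[t_Q-\pi,t_Q+\pi)$, where $|t_Q-\phi_Q|\le1$. By averaging over $t_Q$, we can arrange that the total jump of $\tilde\phi_\tau$ inside $Q$ is at most $C|\Delta\tilde\psi|(Q)\le C\tau$. The jumps on $\partial Q$ have size at most $C(1+\omega_Q)$. So (2) gives
$$W(\tilde\phi_\tau;\overline Q)\le C\tau(1+\omega_Q).\tag{17}$$

If $Q$ is good, then $x_Q$ is flat, by the order in which the centres were chosen. Lemma 15(iii) and (14) give $|\nabla\tilde\psi-e_\tau(x_Q)|\le C\theta_0$ on $Q$. Lemma 15(iv) gives $|ie^{i\phi_Q}-e_\tau(x_Q)|\le C\sqrt{\theta_0}+C\eta_0$. Thus, inside and between good squares, $|[\tilde\phi_\tau]|\le2|[\nabla\tilde\psi]|$. These jumps are controlled by (2) and (16).

Condition (3) and the count of singular centres show that $\tau\sum_{Q\text{ bad}}(1+\omega_Q)$ is bounded. Hence $W(\tilde\phi_\tau)$ is bounded.

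Finally, $\tilde\psi\to\psi$ locally uniformly, and the gradients converge strongly because they have unit length. The bad squares have total area $O(\tau)$. It follows that $\tilde\phi_\tau\to\phi$ in $L^1_{\rm loc}$. ∎

## 5 Proofs of the main results

### 5.1 Compactness and the lower bound

*Proof of Theorem 1, statements 1 and 2.* Statement 1 follows from Propositions 9 and 11. For statement 2, we may assume that the energies converge to a finite limit and use the notation of Section 3.

We have $\mu(B_r(x))/2r\to\Theta(x)$ at $\mathcal H^1$-almost every $x\in S$. By Proposition 10, it suffices to show that
$$\liminf_{r\to0}\frac{\mu(B_r(x))}{2r}\ge\sigma(\phi^-,\phi^+,\nu)\qquad\text{for }x\in J_\phi.$$
We may assume that $x=0$, $\nu=e_1$ and $\phi^-<\phi^+$. Fix a small $\eta>0$. Errors $o(r)$ refer to the limit $n\to\infty$ followed by $r\to0$.

Choose $a\in(-2\eta r,-\eta r)$ and $b\in(\eta r,2\eta r)$ such that, along a subsequence,
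$$\int_{-r}^r\big(|\phi_n(a,y)-\phi^-|+|\phi_n(b,y)-\phi^+|\big)dy=o(r).$$
Apply Lemma 7 on $R=[a,b]\times[-r,r]$, with the index set $I$ of the jump and a small fixed margin. Up to sets of length $o(r)$, each $E_k^n$ has trace $1$ on the left side and $0$ on the right. So the length $l_k$ of $\partial E_k^n\cap\mathring R$ is at least $2r-o(r)$. It is bounded in $n$ by Corollary 6.

Let $\tilde E_k=E_k^n\cup([a-\eta r,a]\times[-r,r])$. Let $\zeta(x_1)$ increase linearly from $0$ at $a-\eta r$ to $1$ at $a$, and equal $1$ thereafter. With the weights $q_k$ of Lemma 14, put
$$u_n=\zeta v_n,\qquad v_n=\sum_{k\in I}(-1)^kq_k1_{\tilde E_k}.$$
The sets are nested. So for any two points, the indices $k$ for which $\tilde E_k$ separates them are consecutive. Lemma 14 therefore gives
$$|v_n(y)-v_n(z)|^2\le\sum_kq_k^2\,|1_{\tilde E_k}(y)-1_{\tilde E_k}(z)|.$$
Hence Lemma 5 applies with $\Lambda_n=\sum_kq_k^2l_k+O(\eta r)+o(r)$. By the divergence theorem,
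$$\int u_n\operatorname{div}m_n=\sum_kq_k\big(l_k-(-1)^k2rh\big)+O(\eta r)+o(r).$$
Now use $2\sqrt{\mu\Lambda}\le\mu+\Lambda$ and $2q_k-q_k^2\ge0$. We obtain
$$\mu(B_{(1+4\eta)r})\ge2r\sum_k(2q_k\gamma_k-q_k^2)-O(\eta r)-o(r)=2r\sigma-O(\eta r)-o(r).$$
Letting $r\to0$ and then $\eta\to0$ proves the claim. ∎

### 5.2 The upper bound

*Proof of Theorem 1, statement 3, and of Theorem 2.* Let $\phi\in\mathcal A_d$. By Propositions 12 and 13, it is the limit of a sequence with bounded energy. So Section 3 applies with some measure $\mu_*=\Theta\mathcal H^1|_S$. In particular, $J_\phi$ is countably rectifiable, and $W(\phi)<\infty$ by statement 2.

In view of Proposition 12 and statement 2, it suffices to find polygonal states arbitrarily close to $\phi$ with wall energy at most $W(\phi)+o(1)$. We modify the states $\tilde\phi_\tau$.

*Step 1: the energy concentrates on $S$.* By (11), the upper limit of (16) as $\tau\to0$ is a number $\eta(\theta_0)$ that tends to $0$ with $\theta_0$. We claim that every bad square satisfies
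$$\tau(1+\omega_Q)\le C(\theta_0)\,\mu_*(B_{8\tau}(x_Q)).$$
By (8), it is enough to show that $\mu_*(B_{8\tau}(x_Q))\ge c(\theta_0)\tau$. If a singular centre lies within $3\tau$ of $x_Q$, this follows from (7). Otherwise $x_Q$ is flat and $\omega_Q>\eta_0$, and it follows from (8) and Lemma 15(iv).

Using the traces of Proposition 10, split $S$ into $S_0=\{m^+=m^-\}$ and $S_1=\{m^+\neq m^-\}$.

*Step 2: the set $S_0$.* By the theorems of Lusin and Egorov, we can choose a compact set $K_0\subset S_0$ with $\mu_*(S_0\setminus K_0)$ as small as we wish, such that:

- $K_0$ is a finite disjoint union of compact subsets of $C^1$ arcs;
- the traces $\phi^\pm$ are continuous on $K_0$;
- the convergence in Proposition 10 is uniform on $K_0$.

For $x\in K_0$, the function $\psi$ is uniformly $o(\tau)$-close to an affine function on $B_{100\tau}(x)$. Hence $\theta_\tau=o(1)$ on $B_{50\tau}(x)$, and $\nabla\tilde\psi=(m^\pm(x))^\perp+o(1)$ on $B_{40\tau}(x)$.

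Let $N_\tau$ be the union of the squares whose centres lie within $9\tau$ of $K_0$. Near each piece of $K_0$, let $\Gamma_\tau$ be a polygon of mesh $\tau$ inscribed in the corresponding arc. In $N_\tau$, redefine $\tilde\phi_\tau$ on the two sides of $\Gamma_\tau$ as the argument of $-i\nabla\tilde\psi$ close to $\phi^\pm$.

This changes only squares within $C\rho$ of $\Gamma_\tau$. By the continuity of $\sigma$, the energy on $\Gamma_\tau\cap N_\tau$ tends to $W(\phi;K_0)$. All other jumps inside $N_\tau$ are covered by (16).

The new jumps on $\partial N_\tau$ have bounded size. Their length is at most a constant times the length of the part of the arcs at distance between $\tau$ and $20\tau$ from $K_0$. This tends to $0$.

For squares outside $N_\tau$, the ball $B_{8\tau}(x_Q)$ misses $K_0$. So Step 1 and (17) give, for every closed set $F$,
$$\limsup_{\tau\to0}W(\tilde\phi_\tau;F)\le C\eta(\theta_0)+W(\phi;K_0)+C(\theta_0)\,\mu_*(F\setminus K_0).\tag{18}$$

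*Step 3: a modification near a point of $S_1$.* Choose a compact set $K_1\subset S_1$ of finite length, with $\mu_*(S_1\setminus K_1)$ small, on which $|h|$ is bounded away from $1$ and $|\phi^+-\phi^-|$ is bounded. In this step and the next, unspecified constants may depend on $K_1$.

Take coordinates at $x\in K_1$ with $\nu=e_1$. The blow-up of $\psi$ is $\psi_*=hz_2\pm\sqrt{1-h^2}\,|z_1|$. We treat the plus sign; for the other sign, interchange maxima and minima. For small $\delta>0$, let
$$\psi^\delta(z)=\min_\pm\Big((h\pm\delta)z_2+\sqrt{1-(h\pm\delta)^2}\,|z_1|\Big),\qquad D=\{\psi_*-\psi^\delta\le\delta\}.$$
The function $\psi_*-\psi^\delta$ is 1-homogeneous. It equals $\delta|z_2|$ on the line $z_1=0$, and it is at least $c\delta^2|z_1|$ by strict concavity. So $D$ consists of two triangles with the common base $\{0\}\times[-1,1]$. Its diameter and area are at most $C/\delta$. Let $\phi^\delta$ be the phase belonging to $\psi^\delta$ that is within $C\delta$ of $\phi^\pm$.

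If $r$ is small and then $\tau$ is small, we have $|\tilde\psi-\psi(x)-\psi_*|<\delta^2r$ on $D'=(1+3\delta)rD$. In $D'$, replace $\tilde\psi$ by
$$\max\{\tilde\psi,\ \psi(x)+t\delta r+\psi^\delta\},\qquad1+\delta\le t\le1+2\delta,$$
with the phase $\tilde\phi_\tau$ or $\phi^\delta$ accordingly. The second function is the larger one on $rD$ and the smaller one on $\partial D'$. So we obtain a polygonal state, in which the old jumps in $rD$ have disappeared.

There are three kinds of new jumps.

- The jump on $\{z_1=0\}$ costs at most $2r(\sigma(\phi^-,\phi^+,\nu)+o_\delta(1))$.
- The other jumps of $\phi^\delta$ have size $O(\delta)$ and length $O(r/\delta)$. They cost $O(\delta^3r)$.
- The interface between the two functions lies in $D'\setminus rD$, which has area $O(r^2)$.

By the coarea formula and (2), the cost of the interface, averaged over $t$, is at most
$$\frac C{\delta^2r}\int_{D'\setminus rD}\big(\delta^5+|\tilde\phi_\tau-\phi^\pm|\big)\le C\delta^3r+o(r).$$
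Here $o(r)$ refers to $\tau\to0$ followed by $r\to0$. For a suitable $t$, the new jumps therefore cost at most $2r(\sigma+o_\delta(1))$, where $o_\delta(1)\to0$ as $\delta\to0$, uniformly on $K_1$.

*Step 4: covering $K_1$.* At $\mathcal H^1$-almost every $x\in K_1$, for small $r$,
$$W(\phi;K_1\cap rD)=(2\sigma+o(1))r,\qquad\mathcal H^1(K_1\cap rD)\ge r,\qquad\mu_*(D')\le(1+4\delta)\mu_*(K_1\cap rD).$$
Moreover, $K_1\cap D'$ carries a fraction at least $c\delta$ of the $\mu_*$-measure of a concentric ball containing $D'$.

Repeated use of the Vitali–Besicovitch theorem now gives finitely many disjoint sets $D'$, disjoint from $K_0$, that cover $K_1$ up to $\mu_*$-measure $\delta$. The interiors of the corresponding sets $rD$ cover $K_1$ up to measure $C\delta$.

Perform Step 3 in each $D'$, and apply (18) to the complement of these interiors. For small $\tau$, the resulting polygonal states are within $C\delta$ of $\phi$ in $L^1(\mathbb T)$. Their wall energy is at most
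$$C\eta(\theta_0)+W(\phi;K_0\cup K_1)+C(\theta_0)\,\mu_*\big(S\setminus(K_0\cup K_1)\big)+o_\delta(1),$$
where the first two constants are those of (18). Choosing $\theta_0$, then $K_0$ and $K_1$, and then $\delta$ completes the proof. ∎

### 5.3 Prescribed winding number in one dimension

*Proof of Theorem 3.* The right-hand side is $\sigma(\phi(-\infty),\phi(\infty),e_1)$ for any phase of the given winding number. The upper bound follows from Lemma 4, since the two local terms are $O(L^{-2})$ for that profile.

For the lower bound, choose increasing points $a_k$, $k\in I$, with $\phi(a_k)=k\pi$. Let $\mathcal G$ be the inverse Fourier transform of $(\varepsilon\xi^2+|\xi|+1)^{-1}$. Then $\mathcal G(0)=L/\pi+O(1)$. Rotating the contour of integration gives
$$\mathcal G(x)=\frac1\pi\int_0^\infty\frac{te^{-t|x|}}{(1-\varepsilon t^2)^2+t^2}\,dt.$$
So $\mathcal G$ is convex and decreases to $0$ on $(0,\infty)$. It is therefore a superposition of the functions $(1-|x|/r)_+$, with a positive measure of total mass $\mathcal G(0)$.

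Let $y_k=(-1)^kq_k$. By Lemma 14,
$$\sum_{j,k}y_jy_k\Big(1-\frac{|a_j-a_k|}r\Big)_+=\frac1r\int_{\mathbb R}\Big(\sum_{a_k\in[t,t+r]}y_k\Big)^2dt\le\sum_kq_k^2=\sigma.$$
If $m$ has energy $E$, then the Cauchy–Schwarz inequality in Fourier space gives
$$\sigma^2=\Big(\sum_ky_k\,(m_1(a_k)-h)\Big)^2\le2E\sum_{j,k}y_jy_k\,\mathcal G(a_j-a_k)\le2E\,\mathcal G(0)\,\sigma.$$
Hence $2E\ge\sigma/\mathcal G(0)$. ∎

## A Technical lemmas

**Lemma 14.** *For every admissible triple there are weights $q_k\in[0,2]$, $k\in I$, such that $\sum q_k\gamma_k=\sum q_k^2=\sigma$ and*
$$\Big(\sum_{k\in I'}(-1)^kq_k\Big)^2\le\sum_{k\in I'}q_k^2$$
*for every set $I'\subset I$ of consecutive integers.*

*Proof.* If $p=0$, then $h=0$ or $|I|\le1$, and $q_k=\gamma_k$ will do. Otherwise let $t=|h|$ and $c=c_p$. Since $\sqrt{2p}\,c=1-c$,
$$p(1+c)^2+(p-1)(1-c)^2=2p,\qquad p(1+c)-(p-1)(1-c)=\sqrt{2p}.\tag{19}$$
Call $k$ large if $\gamma_k=1+t$, and small otherwise. Put $\bar c=\min\{t,c\}$ and $\lambda=1+(t-c)_+/\sqrt{2p}$. Assign the weights as follows:

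- $a=\lambda(1+\bar c)$ to each large index;
- $b=\lambda(1-\bar c)$ to each small index between two large ones;
- $1-t$ to the remaining small indices, of which there are at most two.

Then $1-t\le b\le a\le(1+c)^2\le2$.

If $t\le c$, then $q_k=\gamma_k$. If $t>c$, sum over the $2p-1$ indices from the first large one to the last. By (19),
$$\sum q_k\gamma_k=\sum q_k^2=(\sqrt{2p}+t-c)^2=\sum\gamma_k^2-2(p-1)(t-c)^2.\tag{20}$$
This proves the first assertion.

Suppose that $I'$ begins and ends with large indices and contains $j\le p$ of them. Then
$$(ja-(j-1)b)^2-ja^2-(j-1)b^2=(j-1)\big(j(a-b)^2-2b^2\big)\le0,$$
because $\sqrt{2j}\,\bar c\le1-\bar c$. The alternating sum is at least $a$. So appending a small index at one or both ends preserves the inequality. A single small index gives equality. ∎

**Lemma 15.** *Let $\psi$ be 1-Lipschitz, and define $\theta_\tau$, $\psi_0$, $\psi_1$ as in Sections 3.4 and 4.2. For each $x$ there is a unit vector $e=e_\tau(x)$ with the following properties. Write $z-x=z_\parallel e+z_\perp e^\perp$ and $q(z)=\theta_\tau(x)^2\tau+z_\perp^2/\tau$, and let $z,z'\in\overline B_{2\tau}(x)$.*

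(i) *Each of $\psi(z)-\psi(x)$, $\psi_0(z)-\psi_0(x)$ and $\psi_1(z)-\psi_0(x)$ equals $z_\parallel+O(q(z))$.*

(ii) *If $\pm(\psi(z')-\psi(z))\ge0$, then*
$$\big|z'-z\mp|z'-z|e\big|^2\le C\tau\big(q(z)+|z'-z|-|\psi(z')-\psi(z)|\big).$$

(iii) *If $\tau\le\tau'\le4\tau$ and $z\in B_\tau(x)\cap B_{\tau'}(x')$, then $|e-e_{\tau'}(x')|^2\le C(q(z)+q'(z))/\tau$, where $q'$ belongs to $x'$ and $\tau'$.*

(iv) *For $r\le\tau$, we have $\operatorname{avg}_{B_r(x)}|\nabla\psi-e|^2\le C(\theta_\tau(x)^2\tau/r+r/\tau)$.*

*Proof.* We may assume that $\theta=\theta_\tau(x)$ is small, as the statements are trivial otherwise. Let $y_+$ and $y_-$ be maximum and minimum points of $\psi$ in $\overline B_{4\tau}(x)$. Let $e$ be the direction of $y_+-y_-$.

Since $|y_+-y_-|\ge\psi(y_+)-\psi(y_-)\ge8\tau-\theta^2\tau$, we have
$$y_\pm=x\pm4\tau e+O(\theta^2\tau)e+O(\theta\tau)e^\perp,\qquad|z-y_\pm|=4\tau\mp z_\parallel+O(q(z)).$$
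Thus the two bounds in
$$\psi(y_+)-|z-y_+|\le\psi(z)\le\psi(y_-)+|z-y_-|$$
differ by $O(q(z))$. This gives (i) for $\psi$. It also gives (i) for $\psi_0$, since $\tau\le\theta^2$. For $\psi_1$, use $\psi_0\le\psi_1\le\psi_0(y_-)+|\cdot-y_-|$, which follows from (12).

For (ii) with the plus sign, we have $\psi(z')-\psi(z)\le|z'-y_-|-|z-y_-|+Cq(z)$. Let $\hat e$ be the direction of $z-y_-$. Then $|\hat e-e|^2\le Cq(z)/\tau$, and expanding the squares gives
$$|z'-z|+|z-y_-|-|z'-y_-|\ge\frac c\tau\big|z'-z-|z'-z|\hat e\big|^2.$$
This proves (ii). The minus sign is treated with $y_+$.

For (iii), apply (i) at $x'$, and then (ii) at $x$, to the points $z$ and $z+\tau e_{\tau'}(x')$. For (iv), integrate $|\nabla\psi-e|^2\le2(1-\partial_e\psi)$ along lines parallel to $e$, and use (i). ∎

**Lemma 16.** *If $f$ is continuous and piecewise affine, then $|\Delta f|=|[\nabla f]|\,\mathcal H^1$ on its edges. For finitely many such functions $f_j$, with minimum $f$,*
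$$(\Delta f)_+\le\sum_j1_{\{f_j=f\}}(\Delta f_j)_+.$$
*The same holds for maxima and negative parts. For a Lipschitz cut-off $\zeta\ge0$, any constant vector $e$, and either sign,*
$$\int\zeta\,d|\Delta f|\le2\int\zeta\,d(\Delta f)_\pm+\int|\nabla\zeta|\,|\nabla f-e|.\tag{21}$$

*Proof.* On an edge, the gradient jumps in the normal direction. The density of $\Delta f$ there is the sum of the two one-sided normal derivatives, each taken away from the edge. For a minimum, each of these is at most the corresponding derivative of any $f_j$ attaining the minimum. Maxima are symmetric. Finally, (21) follows from $\int\zeta\,d(\Delta f)=-\int\nabla\zeta\cdot(\nabla f-e)$. ∎
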